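\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\newenvironment{xpl}{\medskip\noindent{\bf Key Example.}\ }{\hfill$\Box$\medskip}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\bf #1.}\ }{\hfill\rule{.5em}{1em}\medskip}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\begin{document}
\sloppy
\title{On the K\"ahler Classes of Positive Scalar Curvature\\ on Complex Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\alpha$ be a K\"ahler class on any compact complex surface. We give a
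necessary and sufficient numerical condition for $\alpha$ to contain a K\"ahler
metric of positive scalar curvature. Besides $c_1\cdot\alpha>0$, it consists of
inequalities attached to finitely many trees of negative curves. These are
automatic on very general blow-ups of $\CP_2$, but can fail on a rational
surface with $b_2=7$. We deduce that a symplectic form $\omega$ on a closed
4-manifold is the K\"ahler form of a metric of positive scalar curvature iff
$c_1\cdot[\omega]>0$. This strengthens results of LeBrun, Brown and Sha.
\end{abstract}

\bigskip
Let $X$ be a compact complex surface, and let $\alpha$ be a K\"ahler class on
$X$. A {\em pair} $(Y,\Delta)$ consists of an iterated blow-up $\pi:Y\to X$,
possibly the identity, and a reduced curve $\Delta=\sum E_i\subset Y$ with
simple normal crossings. Classes on $X$ are pulled back to $Y$ without change
of notation. We call a pair a {\em negative tree} if the dual graph of $\Delta$
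is a tree, every $E_i^2$ is negative, and $K_Y+\Delta$ is not pseudo-effective.

A {\em profile} of $\alpha$ on $(Y,\Delta)$ is a family of real divisors
$$D_t=\sum d_i(t)E_i,\qquad t\geq 0,$$
such that $\alpha-D_t$ is nef for all $t$, where the functions
$d_i:[0,\infty)\to[0,\infty)$ are continuous, convex, integrable, and not all
zero. In particular, each $d_i$ decreases to $0$. If $\Delta_t$ denotes the
support of $D_t$, the {\em weight} of the profile is
$$\cW(D)=\int_0^\infty\big[\alpha\cdot\Delta_t-(K_Y+\Delta_t)\cdot D_t\big]\,dt
\ \in(-\infty,+\infty].$$
By adjunction, each component $E_i$ of $\Delta_t$ contributes to the integrand
its area, plus $d_i(t)$ times the Euler characteristic of the part of $E_i$
which lies on no other component of $\Delta_t$.

Our main result is this:

\begin{thm}\label{main}
For any K\"ahler class $\alpha$ on a compact complex surface $X$, these
conditions are equivalent:
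\begin{description}
\item{(a)} $\alpha$ contains a K\"ahler metric of positive scalar curvature;
\item{(b)} $c_1\cdot\alpha>0$, and every profile of $\alpha$ has positive weight;
\item{(c)} $c_1\cdot\alpha>0$, and every profile of $\alpha$ on a negative tree
has positive weight.
\end{description}
Moreover, as $\alpha$ ranges over a compact set of K\"ahler classes with
$c_1\cdot\alpha>0$, it suffices to check (c) on one fixed finite list of
negative trees. If $X$ is irrational, these have $Y=X$, and consist of
components of singular fibers of the ruling and at most one section.
\end{thm}

In many cases the condition can be worked out completely.

\begin{thm}\label{cases}
\begin{description}
\item{(i)} Let $X$ be a rational surface on which every rational curve $B$
satisfies $c_1\cdot B\geq0$; for example, the blow-up of $\CP_2$ at any number
of very general points. Then a K\"ahler class $\alpha$ contains a K\"ahler
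metric of positive scalar curvature iff $c_1\cdot\alpha>0$.
\item{(ii)} There is a rational surface with $b_2=7$ on which every K\"ahler
class has $c_1\cdot\alpha>0$, but some contain no K\"ahler metric of positive
scalar curvature.
\item{(iii)} Let $X$ be obtained from a $\CP_1$-bundle over a curve of genus
$q\geq1$ by blowing up points in distinct fibers, and let $F$ be the fiber
class. Then a K\"ahler class $\alpha$ contains a K\"ahler metric of positive
scalar curvature iff $c_1\cdot\alpha>0$ and
$\alpha\cdot S>(q-1)\,\alpha\cdot F$ for each of the finitely many sections $S$
with $S^2<0$.
\end{description}
\end{thm}

If the complex structure is allowed to vary, only $c_1\cdot\alpha>0$ remains.

\begin{thm}\label{symp}
For a closed connected symplectic 4-manifold $(M,\omega)$, these conditions are
equivalent:
\begin{description}
\item{(a)} $M$ has a Riemannian metric of positive scalar curvature for which
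the harmonic representative of $[\omega]$ is self-dual;
\item{(b)} for some complex structure on $M$, $\omega$ is the K\"ahler form of a
K\"ahler metric of positive scalar curvature;
\item{(c)} $c_1(\omega)\cdot[\omega]>0$.
\end{description}
\end{thm}

Building on Yau \cite{yau}, LeBrun \cite{leb} showed that a minimal surface of
K\"ahler type has a Riemannian metric of positive scalar curvature exactly when
it has a K\"ahler one, and that this happens exactly for $\CP_2$ and ruled
surfaces. His conjecture that minimality is unnecessary was settled by
Friedman--Morgan \cite{fm} and Brown \cite{brown}. These results produce
{\em some} K\"ahler class, with small exceptional curves. The problem of a
{\em given} class was taken up by Sha, who proved that in any dimension it is
equivalent to a uniform stability condition involving all degenerations of $X$
\cite{sha1,sha2}. Sha solved it for toric manifolds \cite{sha1} and for minimal
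surfaces \cite{sha3}; thus the minimal case of Theorem \ref{cases}(iii) is his.
He also showed that $c_1\cdot\alpha>0$ is insufficient on blow-ups of unstable
ruled surfaces of genus at least $2$. What is added here is the numerical
solution for all surfaces. The main point is that the classification theory of
pairs confines every obstruction to finitely many trees. In Theorem \ref{symp},
the new implication is (c) $\Rightarrow$ (b).

\section{Profiles and the Mabuchi Energy}

All of the analysis used in this section is quoted. It is due to Sha
\cite{sha1}, Sj\"ostr\"om Dyrefelt \cite{sd}, Li \cite{li1,li2},
Mesquita-Piccione \cite{mp}, and Mesquita-Piccione--Witt Nystr\"om \cite{mw}.
Profiles are a two-dimensional form of the test curves of Ross--Witt Nystr\"om
\cite{rw}, and the simplest ones underlie the slope stability of Ross--Thomas
\cite{rt}. Formulas akin to Lemma \ref{slice} appear in \cite{xia,bj,mw}.

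The total scalar curvature of a K\"ahler metric in $\alpha$ is a positive
multiple of $c_1\cdot\alpha$. We therefore set
$$\sigma=c_1\cdot\alpha=-K_X\cdot\alpha,\qquad V=\alpha^2,$$
and assume henceforth that $\sigma>0$. Then \cite{yau} $X$ is either rational or
a blow-up of a $\CP_1$-bundle over a curve of genus $q\geq1$. In particular, $X$
is projective and $H^2(X,\mathbb R)$ is spanned by divisors.

For an irreducible curve $E\subset Y$, let $A(E)=1+\ord_E(K_Y-\pi^*K_X)\geq 1$
be its log discrepancy. Call an effective real divisor $D$ on $Y$
{\em admissible} if its support $\Delta$ has simple normal crossings and
$P=\alpha-D$ is nef. For such a divisor, put
$$w(D)=\alpha\cdot\Delta-(K_Y+\Delta)\cdot D,\qquad
h(D)=\sum_{E\subset\Delta}A(E)\,P\cdot E\geq0 .$$
A $\pi$-exceptional curve $E\not\subset\Delta$ has
$0\leq P\cdot E=-D\cdot E\leq0$. Hence
\begin{equation}\label{w}
w(D)=\sigma+P\cdot(K_Y+\Delta)=h(D)-K_X\cdot D .
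\end{equation}
Notice also that $\alpha\cdot D=V-\alpha\cdot P\leq V$. For a profile we write
$P_t=\alpha-D_t$ and
$$\cJ(D)=\int_0^\infty(V-P_t^2)\,dt .$$

\begin{lem}\label{push}
Let $\rho:Y'\to Y$ be a birational morphism of blow-ups of $X$, let $D'$ be
admissible on $Y'$, and set $D=\rho_*D'$. Then the supports satisfy
$\Delta'\supset\rho^{-1}(\Delta)$. If $\Delta$ has simple normal crossings, then
$D$ is admissible and $w(D)\leq w(D')$.
\end{lem}
\begin{proof}
The push-forward $P$ of the nef class $P'$ is nef, and $D'-\rho^*D$ is effective
by the negativity lemma. This gives the inclusion. If $\Delta$ has simple normal
crossings, $K_{Y'}+\Delta'-\rho^*(K_Y+\Delta)$ is therefore effective. Intersect
it with $P'$ and use (\ref{w}).
\end{proof}

\begin{lem}\label{izumi}
There is a constant $C=C(X,\alpha)$ such that every profile satisfies
$$0<\cJ(D)\leq C\int_0^\infty h(D_t)\,dt .$$
\end{lem}
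\begin{proof}
We have $V-P^2=\alpha\cdot D+P\cdot D\geq 0$. If this vanishes, then
$\alpha\cdot D=D^2=0$, so $D=0$ by the Hodge index theorem. Thus $\cJ>0$.

Convexity gives $-t\,d_i'(t)\leq d_i(0)$, and so
$$\cJ(D)=\int_0^\infty t\,\frac{d}{dt}P_t^2\,dt
\leq2\int_0^\infty\sum_{E_i\subset\Delta_t}d_i(0)\,P_t\cdot E_i\,dt .$$
Fix a very ample $L$ on $X$ with $L-\alpha$ ample. Since $L-d_i(0)E_i$ is big,
some effective $\mathbb Q$-divisor $G\equiv L$ on $X$ has
$\ord_{E_i}G\geq d_i(0)$. By Izumi's inequality,
$\ord_{E_i}G\leq A(E_i)\max_x\mathrm{mult}_xG\leq A(E_i)L^2$. So we may take
$C=2L^2$.
\end{proof}

\begin{xpl}
Let $E_7$ be the negative section of the Hirzebruch surface $\mathbb F_7$. Blow
up two points of one fiber, away from $E_7$. Then blow up one general point of
the first exceptional curve, and two general points of the second. The
resulting surface $X$ has $b_2=7$ and $K_X^2=3$. By Riemann--Roch $-K_X$ is
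effective, so every K\"ahler class has $\sigma>0$.

The proper transform $\Phi$ of the fiber has $\Phi^2=-2$, and meets three
disjoint smooth rational curves $E_2,E_3,E_7$ with $E_j^2=-j$. Set
$$\Delta=\Phi+E_2+E_3+E_7,\qquad Z=\Phi+\tfrac12E_2+\tfrac13E_3+\tfrac17E_7 .$$
Then $Z\cdot E_j=0$ and $Z\cdot\Phi=-\frac{43}{42}$, so $\Delta$ is negative
definite. Moreover,
$(K_X+\Delta)\cdot Z=1-\frac12-\frac13-\frac17=\frac1{42}$.

Given an ample class $L$, there is a divisor $N$ with positive coefficients on
$\Delta$ such that $L+N$ is orthogonal to all four curves. Scale $L$ so that
$N\geq Z$. For $0\leq u\leq1$, the class $L+N-uZ$ is then non-negative on the
four curves, and hence nef. So $\alpha=(1+\eta)L+N$ is a K\"ahler class for
each $\eta>0$, and $D_t=(1-t)_+Z$ is a profile of $\alpha$. Its weight
$$\cW(D)=\eta\,L\cdot\Delta-\tfrac1{84}$$
is negative when $\eta$ is small.
\end{xpl}

We now recall the relevant degenerations. Let $\cX\to X\times\CP_1$ be a
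$\mathbb C^*$-equivariant projective modification which is an isomorphism away
from the fiber $\cX_0$ over $z=0$. We assume that $\cX$ is smooth and that
$$\cX_0=\widetilde X+\sum b_i\cE_i$$
has simple normal crossing support, where $\widetilde X$ is the proper transform
of $X\times0$. A {\em model} will mean such an $\cX$ together with a class
$$\cA=\alpha+T\cX_0-\sum b_i\tau_i\cE_i,$$
where $T$ and the $\tau_i$ are real, $T>0$, and $T>\tau_i$ for all $i$. Such a
class is big. Set $\bar s=2\sigma/V$ and
$K^{\log}=K_{\cX/\CP_1}+\cX_{0,\rm red}-\cX_0$. Using positive intersection
products \cite{bfj}, define as in \cite{li2,mw}
\begin{equation}\label{MJ}
M(\cA)=K^{\log}\cdot\langle\cA^2\rangle+\frac{\bar s}{3}\vol(\cA),\qquad
J(\cA)=\langle\cA\rangle\cdot\alpha^2-\frac13\vol(\cA).
\end{equation}
When $\cA$ is nef, these are ordinary intersection numbers.

For a finite-energy geodesic ray $\ell$ of potentials in $\alpha$, let
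$M\{\ell\}$ and $J\{\ell\}$ be the slopes at infinity of the Mabuchi energy and
of Aubin's $J$-functional, normalized to match (\ref{MJ}). We will use three
facts, all valid for real K\"ahler classes.
\begin{description}
\item{(I)} The class $\alpha$ contains a K\"ahler metric of positive scalar
curvature iff there is a $\delta>0$ such that
$M\{\ell\}+\bar sJ\{\ell\}\geq\delta J\{\ell\}$ for all $\ell$. This is
\cite[Theorem A]{sha1}; see \cite[\S\S1--3]{sha2} for this normalization.
\item{(II)} If the class $\cA$ of a model is K\"ahler, there is a ray with
$M\{\ell\}=M(\cA)$ and $J\{\ell\}=J(\cA)$ \cite{sd}.
\item{(III)} If $M\{\ell\}<\infty$, there are models $(\cX_k,\cA_k)$ with
$J(\cA_k)\to J\{\ell\}$ and $\limsup M(\cA_k)\leq M\{\ell\}$.
\end{description}
Fact (III) is the combination of the two steps by which \cite[Theorem A]{mw} is
proved, following \cite{li1,li2}. First, such a ray is maximal, and its
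non-Archimedean potential $\varphi$ satisfies $J(\varphi)=J\{\ell\}$ and
$M(\varphi)\leq M\{\ell\}$ \cite[\S\S5--6]{mp}. Second, $\varphi$ is a strong
limit, with convergence of entropy, of the envelopes defined by models, and the
functionals of these envelopes are given by (\ref{MJ}) \cite{mw}.

If $B$ is an effective divisor on $Y$ with $\alpha-B$ pseudo-effective, let
$\widehat B$ be the sum of $B$ and the negative part of the Zariski
decomposition of $\alpha-B$. This is the least divisor $D\geq B$ for which
$\alpha-D$ is nef. It follows that $B\mapsto\widehat B$ is monotone, convex and
lower semi-continuous, and so takes continuous convex decreasing families to
families of the same kind.

\begin{lem}\label{slice}
Each model determines a family $D$, which is either zero or a profile, such
that
$$M(\cA)+\bar sJ(\cA)=2\cW(D),\qquad J(\cA)=\cJ(D).$$
\end{lem}
\begin{proof}
By \cite[\S4]{bhj}, there are curves $E_i$ on a blow-up $Y$ of $X$, not
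necessarily distinct, and rational numbers $c_i>0$, such that
$$b_i^{-1}\ord_{\cE_i}(fz^k)=c_i\ord_{E_i}(f)+k,\qquad
K^{\log}=K_X+\sum b_ic_iA(E_i)\cE_i$$
for all rational functions $f$ on $X$. Let $B_t$ be the least effective divisor
on $Y$ whose coefficient along $E_i$ is at least $(\tau_i-t)/c_i$ for every $i$.
This family is convex and decreasing, and $B_T=0$. Let $t_*$ be the least
$t\geq0$ for which $\alpha-B_t$ is pseudo-effective. By convexity, $\alpha-B_t$
is big for $t>t_*$.

Suppose for a moment that all the data are rational. For divisible $m$, the
weight spaces of $H^0(\cX,m\cA)$ are then $z^{k-mT}H^0(Y,m(\alpha-B_{k/m}))$,
where $0\leq k\leq mT$ is the order of vanishing along $\widetilde X$. Therefore
\begin{equation}\label{vol}
\vol(\cA)=3\int_0^T\vol(\alpha-B_t)\,dt ,
\end{equation}
and the asymptotic order of vanishing of $\cA$ along $\widetilde X$ is $t_*$.
Both statements extend to real data by continuity. The negative part of $\cA$
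is supported in $\cX_0$, and $\cE_i\cdot\alpha^2=0$. So
$\langle\cA\rangle\cdot\alpha^2=V(T-t_*)$.

For $t\geq t_*$, set $D_t=\widehat B_t$ and $P_t=\alpha-D_t$. After pulling back
to a further blow-up, we may assume that the support has simple normal
crossings. Since $\vol(\alpha-B_t)=P_t^2$, we obtain
$J(\cA)=\int_{t_*}^T(V-P_t^2)\,dt$.

Now replace $\cA$ by $\cA+\eta K^{\log}$. This replaces $\alpha$ by
$\alpha+\eta K_X$, and $\tau_i$ by $\tau_i-\eta c_iA(E_i)$. For
$t\notin\{\tau_i\}$ and small $\eta$, it thus subtracts $\eta A(E)$ from the
coefficient of each component $E$ of $B_t$. The volume is locally Lipschitz, and
its derivative on the big cone is given by positive products \cite{bfj}. We may
therefore differentiate (\ref{vol}) under the integral. As $P_t$ is orthogonal
to each component of $D_t-B_t$, the result is
$$K^{\log}\cdot\langle\cA^2\rangle
=2\int_{t_*}^T\big[P_t\cdot K_X+h(D_t)\big]dt
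=2\int_{t_*}^T\big[w(D_t)-\sigma\big]dt .$$
Adding $\bar s\langle\cA\rangle\cdot\alpha^2=2\sigma(T-t_*)$, we see that
$t\mapsto D_{t_*+t}$ has the required properties.
\end{proof}

\begin{lem}\label{approx}
If $D$ is a profile of finite weight, there are models with $\cA_k$ K\"ahler,
$J(\cA_k)\to\cJ(D)$, and $\limsup\,[M(\cA_k)+\bar sJ(\cA_k)]\leq2\cW(D)$.
\end{lem}
\begin{proof}
We first simplify $D$ by three approximations. Each converges in $L^1$, so that
$\cJ$ converges as well.

Let $B^k_t=(D_t-D_k)_+$, taken coefficient by coefficient, and let
$D^k_t=\widehat{B^k_t}$. Then $B^k_t\leq D^k_t\leq D_t$, so $D^k\to D$ in $L^1$.
By (\ref{w}), $w(D^k_t)\leq w(D_t)+(D_t-D^k_t)\cdot(K_Y+\Delta_t)$. We may thus
assume that $D_t=0$ for large $t$.

Next, interpolate linearly between closely spaced rational times
$0=t_0<\dots<t_m$, with $D_{t_m}=0$. This gives a profile, whose weight tends to
$\cW(D)$ as the mesh tends to zero. So assume that $D$ is of this form.

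Convexity, the supports of the $D_{t_j}$, and the inequalities
$D_{t_j}\cdot E\leq0$ for $\pi$-exceptional $E$ are rational linear conditions
on the divisors $D_{t_j}$. They are therefore satisfied by rational divisors
$D'_{t_j}$ arbitrarily close to these. Given a small rational $\eta>0$, choose
$D'$ so close that $(1-\eta)D'_{t_j}\leq D_{t_j}$, and that
$\alpha-(1-\eta)D'_{t_j}$ is positive on the non-exceptional components of
$\Delta$. This class is then non-negative on every component of $\Delta$, and
exceeds $P_{t_j}$ by an effective divisor supported in $\Delta$. So it is nef.
Replacing $D$ by $(1-\eta)D'$, we may assume that the $D_{t_j}$ are rational.

Choose $r$ so that all $rt_j$ and $rD_{t_j}$ are integral. Since $-rD_{t_j}$ is
$\pi$-nef, $\cO_Y(-rD_{t_j})$ is generated by an ideal sheaf $\mathfrak a_j$ on
$X$ \cite[\S12]{lip}. Let $\cX$ be an equivariant log resolution of the ideal
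$\sum_jz^{rt_j}\mathfrak a_j$, and let $r\Theta$ be the divisor which this ideal
defines on $\cX$. Set $\cA=\alpha+T\cX_0-\Theta$, where $T>t_m$. On a common
resolution of $\cX$ and $Y\times\CP_1$, we have
$\Theta\leq\Theta_j:=D_{t_j}+t_j\cX_0$ for all $j$, and near any given point
equality holds for some $j$. The identity
$$\cA=P_{t_j}+(T-t_j)\cX_0+(\Theta_j-\Theta)$$
therefore shows that $\cA$ is nef.

We claim that Lemma \ref{slice} assigns $D$ to this model. Work on a blow-up
carrying both $D_t$ and the divisors $B_t$ of that lemma. The valuation
$fz^k\mapsto c\ord_E(f)+k$ takes the value $\min_t(c\ord_ED_t+t)$ on $\Theta$.
Hence $B_t\leq D_t$ and $t_*=0$. Since $\ord_ED_t$ is convex in $t$, Legendre
duality also shows that $fz^k$ vanishes along $l\Theta$ iff
$\ord_Ef\geq l\ord_ED_{k/l}$ for all $E$. So $B_t$ and $D_t$ impose the same
conditions on sections of line bundles from $X$, and by continuity
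$\vol(\alpha-B_t)=P_t^2$. Thus $G=D_t-\widehat B_t$ is effective, and the nef
classes $P_t$ and $P_t+G$ have the same square, which is positive for $t>0$.
This forces $P_t\cdot G=G^2=0$, and so $G=0$, as claimed.

Finally, for large $T$ the same $\cX$ carries a K\"ahler model class $\cA'$. The
classes $(1-\eta)\cA+\eta\cA'$ are K\"ahler, and their invariants converge to
those of $\cA$ as $\eta\to0$.
\end{proof}

\begin{thm}\label{uniform}
A K\"ahler class with $\sigma>0$ contains a K\"ahler metric of positive scalar
curvature iff there is a $\delta>0$ such that $\cW\geq\delta\cJ$ for all its
profiles.
\end{thm}
\begin{proof}
Necessity follows from (I), (II) and Lemma \ref{approx}. Conversely, the
inequality and Lemma \ref{slice} give $M+\bar sJ\geq2\delta J$ for all models.
By (III) the same holds for all rays, and (I) applies.
\end{proof}

It will be convenient to perturb the weight linearly, by setting
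$$w_\eps(D)=w(D)-\eps\,\alpha\cdot D,\qquad
\cW_\eps(D)=\int_0^\infty w_\eps(D_t)\,dt.$$
On a single pair, positivity is automatically uniform:

\begin{lem}\label{compact}
Suppose that every profile of $\alpha$ on a given pair $(Y,\Delta)$ has positive
weight. Then there is an $\eps>0$ such that $\cW_\eps\geq0$ for all these
profiles.
\end{lem}
\begin{proof}
Let $|D|$ be the sum of the coefficients of $D$. The admissible divisors
supported in $\Delta$ form a compact set, as one sees by intersecting with an
ample class. On this set $w\geq-C|D|$. Moreover, $w$ is lower semi-continuous by
(\ref{w}), since each $P\cdot E_i$ is non-negative.

There are $c,\eta>0$ such that $w(D)\geq c|D|$ whenever $|D|\leq\eta$. Indeed,
if $D$ has a non-exceptional component $E$, then $w(D)\geq\alpha\cdot E-C|D|$.
Otherwise $w(D)=h(D)\geq\sum|D\cdot E|$, summed over all the exceptional curves,
and their intersection matrix is non-degenerate.

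If the lemma fails, there are profiles $D^j$ with $\cW_{1/j}(D^j)<0$. Rescale
$t$ so that $\int|D^j_t|\,dt=1$. Then $\limsup\cW(D^j)\leq0$. Also
$|D^j_t|\leq1/t$, so that $w(D^j_t)\geq c|D^j_t|$ for $t\geq1/\eta$. A
subsequence converges pointwise on $(0,\infty)$ to a convex integrable family
$D$, which we extend continuously to $t=0$. Fatou's lemma gives $\cW(D)\leq0$,
so $D=0$ by hypothesis. But then
$$\cW(D^j)\geq-C\int_0^{1/\eta}|D^j_t|\,dt+c\int_{1/\eta}^\infty|D^j_t|\,dt
\longrightarrow c>0,$$
which is a contradiction.
\end{proof}

\section{Classification of Pairs and Scalar Curvature}

By (\ref{w}), an admissible divisor can have $w(D)<\sigma$ only if $K_Y+\Delta$
is not pseudo-effective. We begin with some classical consequences of this
condition. For a component $E$ of $\Delta$, let $v(E)=E\cdot(\Delta-E)$. If $Y$
is irrational, $F$ denotes the fiber of its ruling.

\begin{lem}\label{log}
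Let $(Y,\Delta)$ be a pair with $\Delta$ connected and $K_Y+\Delta$ not
pseudo-effective. Then the dual graph of $\Delta$ is a tree. Moreover:
\begin{description}
\item{(i)} If $Y$ is irrational, then $\Delta\cdot F\leq1$, and $K_Y+2E$ is
pseudo-effective for any section $E$ with $E^2\geq0$.
\item{(ii)} If $Y$ is rational, then every component $E$ of $\Delta$ is
rational, and $K_Y+\Delta+E$ is effective whenever $v(E)+E^2\geq2$.
\end{description}
\end{lem}
\begin{proof}
(i) The minimal model program for $K_Y+\Delta$ ends in a Mori fiber space, and
all its extremal rays are spanned by rational curves \cite{km}. These lie in
fibers of the ruling, so the last ray is spanned by $F$, and
$(K_Y+\Delta)\cdot F<0$. Thus $\Delta$ consists of fiber components and at most
one section, and is a tree. Given a section $E$, we can blow $Y$ down to a
$\CP_1$-bundle without touching $E$. This shows that $K_Y+2E$ is numerically
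the sum of $(2q-2+E^2)F$ and an effective divisor.

(ii) For a non-zero effective divisor $B$, Riemann--Roch gives
$h^0(K_Y+B)\geq1+\frac12B\cdot(K_Y+B)$. Taking $B=\Delta$ shows that $\Delta$
has arithmetic genus $0$, and so is a tree of rational curves. Taking
$B=\Delta+E$ then gives $h^0(K_Y+\Delta+E)\geq v(E)+E^2-1$.
\end{proof}

\begin{lem}\label{split}
In the situation of Lemma \ref{log}, let $E$ be a component of $\Delta$ with
$E^2\geq0$, and let $\Delta'$ be a union of other components such that
$(K_Y+\Delta')\cdot E>0$. Then
$$K_Y+\Delta'+2E\equiv Z_++Z_-,$$
where $Z_+$ is nef and $Z_-$ is an effective divisor disjoint from $E$.
\end{lem}
\begin{proof}
Let $N=\sum N_i$ be the sum of those components of $\Delta'$ which meet $E$. It
suffices to decompose $Z=K_Y+N+2E$ in this way. If $Y$ is irrational, $E$ must
be a section, since $(K_Y+\Delta')\cdot F<0$. If $Y$ is rational, the hypothesis
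says that $N\cdot E>2+E^2$. In both cases, Lemma \ref{log} applied to $E+N$
shows that $Z$ is pseudo-effective.

The $N_i$ are disjoint smooth rational curves, so $Z\cdot N_i=0$. Also
$Z\cdot E>0$. An irreducible curve $G$ with $Z\cdot G<0$ therefore has $G^2<0$
and $K_Y\cdot G<-(N+2E)\cdot G\leq0$. It is thus a $(-1)$-curve disjoint from
$E+N$. Blow it down and repeat, until the image of $Z$ is nef. Its pull-back is
$Z_+$, and $Z-Z_+$ is the relative canonical divisor, which is effective and
disjoint from $E$.
\end{proof}

The next result is the heart of the proof.

\begin{prop}\label{reduce}
Let $\cK$ be a compact set of K\"ahler classes on $X$ with $\sigma>0$. There is
an $\eps_0>0$, and a finite list of negative trees as described in Theorem
\ref{main}, with the following property. If $\alpha\in\cK$ and
$0<\eps\leq\eps_0$, and if some profile of $\alpha$ has $\cW_\eps<0$, then so
does some profile on a tree in the list.
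\end{prop}
\begin{proof}
Below, ``bounded'' means bounded in terms of $X$ and $\cK$ alone. Choose $C_0>0$
so that $C_0\alpha-K_X$ is nef for all $\alpha\in\cK$. We require that
$\eps_0V\leq\sigma/2$ on $\cK$, and will shrink $\eps_0$ once more in Step 3.

\smallskip
{\em Step 1: Normalization.} Among all profiles with $\cW_\eps<0$, choose one
for which the curve $\Gamma=\pi_*\Delta_0\subset X$ has the fewest components.
It is non-empty, since $w_\eps=h\geq0$ on exceptional divisors.

The part of $D$ carried by a connected component of $\Delta_0$ is again a
profile, and $\cW_\eps$ is additive over these parts. So we may assume that
$\Delta_0$, and hence $\Gamma$, is connected. By Lemma \ref{push}, $Y$ is a log
resolution of $\Gamma$, and pushing $D$ forward to the minimal log resolution
does not increase $\cW_\eps$. We therefore take $Y$ to be this minimal
resolution, and $\Delta=\Delta_0=\pi^{-1}(\Gamma)$.

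The function $f(a)=\int_a^\infty w_\eps(D_t)\,dt$ is negative at $0$ and tends
to $0$. Before its first zero, if it has one, there must be an $a$ with
$w_\eps(D_a)<0$; and $f(a)<0$. Replace $D_t$ by $D_{a+t}$. This leaves $\Gamma$
unchanged, by minimality, and so leaves $\Delta$ unchanged, by Lemma \ref{push}.
Now $w(D_0)<\eps V\leq\sigma/2$, and (\ref{w}) yields
\begin{equation}\label{star}
P_0\cdot(K_Y+\Delta)<-\frac\sigma2,\qquad h(D_0)\leq\frac\sigma2+C_0V .
\end{equation}
In particular, Lemma \ref{log} applies. For any component $E$ of $\Delta$, we
also get
\begin{equation}\label{big}
K_Y+\Delta+E\ \mbox{ pseudo-effective}\quad\Longrightarrow\quad
P_0\cdot E>\frac\sigma2 .
\end{equation}

\smallskip
{\em Step 2: The number of blow-ups is bounded.} If $X$ is irrational, $\Gamma$
consists of fiber components and at most one section. It already has simple
normal crossings, so $Y=X$.

Suppose that $X$ is rational. A $\pi$-exceptional $(-1)$-curve $E$ has
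$v(E)\geq3$, because $\Delta$ is a tree and the resolution is minimal. By Lemma
\ref{log}(ii) and (\ref{big}), $P_0\cdot E>\sigma/2$. The sum of $A(E)$ over all
such curves is thus at most $2h(D_0)/\sigma$, which is bounded. Every blown-up
point lies under one of these curves, and $A(E)$ exceeds the number of blown-up
points lying under $E$. This proves the claim.

\smallskip
{\em Step 3: Rational components with $E^2\leq1$ have bounded area.} If $X$ is
irrational, then $\alpha\cdot E\leq\alpha\cdot F$. So let $X$ be rational. We
use a Riemann--Roch argument familiar from the study of bounded negativity; cf.\
\cite{hao}. The divisor $2K_Y+E$ is not effective, as otherwise $2(K_Y+\Delta)$
would be. If $-K_Y-E$ is effective, then $\alpha\cdot E\leq\sigma$. In the
remaining case,
$$0\geq\chi(2K_Y+E)=K_Y^2-2-E^2 ,$$
so $E^2$ is bounded, by Step 2.

Set $H=-K_Y+\lambda P_0$. By (\ref{star}), $H^2\geq K_Y^2+\lambda\sigma$, and so
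$H^2\geq1$ for a bounded $\lambda>0$. The numbers
$$H\cdot\alpha=\sigma+\lambda P_0\cdot\alpha,\qquad
H\cdot E=2+E^2+\lambda P_0\cdot E$$
are bounded, since $0\leq P_0\cdot\alpha\leq V$ and $0\leq P_0\cdot E\leq h(D_0)$.
The projections of $\alpha$ and $E$ to the negative definite space $H^\perp$
thus have bounded squares, and the Cauchy--Schwarz inequality bounds
$\alpha\cdot E$.

We now shrink $\eps_0$ so that $\eps_0\,\alpha\cdot E\leq1$ for all such
components.

\smallskip
{\em Step 4: Every component is negative.} Suppose that some component $E$ has
$E^2\geq0$. Then $E$ is nef, and is not exceptional. Since $\cW(D)$ is finite,
the coefficient $x(t)$ of $E$ is positive exactly on a bounded interval $[0,T)$.
Put $c=x(0)$ and
$$D'_t=D_t-x(t)E,\qquad p(t)=P_t\cdot E,\qquad k(t)=(K_Y+\Delta'_t)\cdot E ,$$
where $\Delta'_t$ is the support of $D'_t$. As $E$ is nef, $D'$ is zero or a
profile, $p\geq0$ is non-decreasing, and $k$ is non-increasing. The minimality
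of $\Gamma$ implies that
\begin{equation}\label{tails}
\int_a^\infty w_\eps(D'_t)\,dt\geq0\quad\mbox{for all }a\geq0 .
\end{equation}
For $t<T$, equation (\ref{w}) gives
\begin{equation}\label{diff}
w(D_t)=w(D'_t)+p-xk .
\end{equation}
Let $\theta(t)=x(t)/c$ if $k(t)>0$, and let $\theta(t)=0$ otherwise. We claim
that
\begin{equation}\label{claim}
w_\eps(D_t)\geq(1-\theta)\,w_\eps(D'_t)+\Big(1-\frac{2x}{c}\Big)p
\qquad\mbox{for }t<T .
\end{equation}

First suppose that $k(t)\leq0$. By (\ref{diff}), the claim then says that
$\eps c\,\alpha\cdot E\leq2p-ck$. If $K_Y+\Delta+E$ is pseudo-effective, this
holds because (\ref{big}) gives
$$\eps c\,\alpha\cdot E\leq\eps V\leq\sigma/2<p(0)\leq p(t).$$
If not, Lemma \ref{log} shows that $E$ is rational and $v(E)+E^2\leq1$. Then
$k\leq v(E)-2-E^2\leq-1$, while $\eps\,\alpha\cdot E\leq1$ by Step 3, and the
claim again holds.

Now suppose that $k(t)>0$. The class
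$$Q=\alpha-D'_t-cE=P_0+(D'_0-D'_t)$$
is pseudo-effective. Write $K_Y+\Delta'_t+2E\equiv Z_++Z_-$ as in Lemma
\ref{split}. Then $Q\cdot Z_+\geq0$, and
$Q\cdot Z_-=(\alpha-D'_t)\cdot Z_-\geq0$. Since $Q\cdot E=p-(c-x)E^2\leq p$, it
follows that
$$0\leq Q\cdot(K_Y+\Delta'_t+2E)\leq w(D'_t)-\sigma-ck+2p .$$
Multiplying by $\theta$ and using (\ref{diff}), we find that
$$w(D_t)\geq(1-\theta)\,w(D'_t)+\theta\sigma+(1-2\theta)p .$$
On the other hand, $D'_t+cE\leq D_0$, so
$$\eps\,\alpha\cdot D_t
=(1-\theta)\,\eps\,\alpha\cdot D'_t+\theta\eps\,\alpha\cdot(D'_t+cE)
\leq(1-\theta)\,\eps\,\alpha\cdot D'_t+\theta\sigma .$$
Subtracting proves (\ref{claim}).

By convexity, $x(t)/c\leq1-t/T$. Since $p$ is non-negative and non-decreasing,
$$\int_0^T\Big(1-\frac{2x}c\Big)p\,dt\geq
\int_0^T\Big(\frac{2t}T-1\Big)p\,dt\geq0 .$$
The function $\theta:[0,\infty)\to[0,1]$ is non-increasing, and vanishes for
$t\geq T$, where $D_t=D'_t$. So each set $\{\theta<u\}$ with $u>0$ is a
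half-line, and (\ref{claim}) and (\ref{tails}) give
$$\cW_\eps(D)\geq\int_0^\infty(1-\theta)\,w_\eps(D'_t)\,dt
=\int_0^1\!\int_{\{\theta<u\}}w_\eps(D'_t)\,dt\,du\geq0 .$$
This contradiction shows that $(Y,\Delta)$ is a negative tree.

\smallskip
{\em Step 5: Finiteness.} Let $X$ be irrational. If two negative sections $S,S'$
meet the same component of every singular fiber, then $S-S'$ is numerically a
multiple of $F$. So $2S\cdot S'=S^2+S'^2<0$, and $S=S'$. There are thus only
finitely many negative sections, and finitely many possibilities for $\Delta$.

Let $X$ be rational, and let $n$ be the number of blow-ups in $\pi$. A tree is
bipartite, and disjoint negative curves are linearly independent, so $\Delta$
has at most $2b_2(Y)$ components. By Step 3, their images in $X$ have bounded
degree, and hence bounded multiplicities. Together with Step 2, this leaves
finitely many possibilities for $n$ and for the classes
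$e_1,\dots,e_r\in\mathrm{Pic}(X)\oplus\mathbb Z^n$ of the components.

Fix one such possibility. The $n$-fold iterated blow-ups of $X$ are the fibers
$Y_z$ of a smooth projective family, over which every class extends as a line
bundle. The parameters $z$ for which each $e_i$ is the class of a reduced
irreducible curve form a constructible set. For any such $z$, adjunction and the
numbers $e_i\cdot e_j$ show that these curves are smooth and rational, and form
a simple normal crossing tree $\Delta_z$. Write the constructible set as a
finite union of irreducible locally closed sets $U_j$. By semi-continuity, there
is a point $z_j\in U_j$ such that each of the countably many line bundles with a
non-zero section on $Y_{z_j}$ has one on every $Y_z$, $z\in U_j$. A class which
is nef on some $Y_z$, $z\in U_j$, is then nef on $Y_{z_j}$. So the coefficients
of any profile on $(Y_z,\Delta_z)$ define a profile on
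$(Y_{z_j},\Delta_{z_j})$, with the same $\cW_\eps$ and the same value of
$P_0\cdot(K_Y+\Delta)$. In view of (\ref{star}), we may take our list to consist
of those pairs $(Y_{z_j},\Delta_{z_j})$ which are negative trees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{uniform} and Lemma \ref{izumi} show that (a) implies (b), and (b)
obviously implies (c). Suppose that (c) holds for the trees in the list of
Proposition \ref{reduce}. By Lemma \ref{compact}, there is an
$\eps\in(0,\eps_0]$ such that $\cW_\eps\geq0$ on all of them. By the
proposition, $\cW_\eps\geq0$ for every profile. Equation (\ref{w}) now gives
$$\int_0^\infty h(D_t)\,dt\leq\cW(D)+C_0\int_0^\infty\alpha\cdot D_t\,dt
\leq\Big(1+\frac{C_0}\eps\Big)\cW(D).$$
So $\cW\geq\delta\cJ$ for some $\delta>0$, by Lemma \ref{izumi}, and (a) follows
from Theorem \ref{uniform}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cases}]
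(i) By Lemma \ref{log}, a negative tree consists of rational curves. A profile
on it therefore has $K_X\cdot D_t\leq0$, and $\cW\geq\int h\,dt>0$ by (\ref{w})
and Lemma \ref{izumi}.

The hypothesis holds for the blow-up of $\CP_2$ at distinct points of a smooth
cubic, since $-K_X$ is then represented by a smooth elliptic curve. A rational
curve on a very general blow-up specializes to a sum of rational curves on such
a surface, so the hypothesis also holds for very general points.

(ii) This follows from the Key Example and Theorem \ref{main}.

(iii) Put $b=\alpha\cdot F$. Assume the stated inequalities, and consider a
profile supported on singular fibers and at most one negative section $S$. Let
$x(t)$ be the coefficient of $S$. Then $x\leq b$, since $P_t\cdot F\geq0$. We may
assume that the weight is finite, so that $x>0$ exactly on a bounded, possibly
empty, interval $[0,T)$. Every component $E$ of a singular fiber has
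$K_X\cdot E=-1$ and $(K_X+S)\cdot E\leq0$. Hence $w(D_t)\geq h(D_t)$ for
$t\geq T$, while for $t<T$
$$w(D_t)\geq\sigma+P_t\cdot(K_X+S)=\alpha\cdot S-(K_X+S)\cdot D_t
\geq\alpha\cdot S-(2q-2)x(t).$$
If $T=0$, the weight is positive by Lemma \ref{izumi}. Otherwise convexity gives
$\int x\,dt\leq Tb/2$, and $\cW\geq T[\alpha\cdot S-(q-1)b]>0$.

Conversely, suppose that $\sigma>0$, but that $\alpha\cdot S\leq(q-1)b$ for some
section $S$. Let $\Phi_j$ be the component of the $j$th singular fiber which
meets $S$, and let $a_j=\alpha\cdot\Phi_j\in(0,b)$. For $0\leq x\leq b$, set
$$D(x)=xS+\sum_j(x-a_j)_+\Phi_j,\qquad P(x)=\alpha-D(x).$$
Then $P(x)\cdot\Phi_j=(a_j-x)_+$, and
\begin{equation}\label{sec}
\sigma+P(x)\cdot(K_X+S)=\alpha\cdot S-(2q-2)x .
\end{equation}
The class $P(b)$ is orthogonal to all fiber components, so $P(b)=mF$ for some
$m$; and (\ref{sec}) shows that $m\geq\sigma>0$. The concave function
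$P(x)\cdot S$ is positive at $x=0$ and $x=b$, and hence in between. Since
$P(x)=mF+D(b)-D(x)$, it follows that $P(x)$ is nef. Thus $D_t=D((b-t)_+)$ is a
profile. For $x>0$, the left side of (\ref{sec}) is $w(D(x))$, so the weight is
$b[\alpha\cdot S-(q-1)b]\leq0$. Theorem \ref{main} now excludes positive scalar
curvature.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symp}]
A K\"ahler form is self-dual and harmonic, so (b) implies (a).

That (a) implies (c) is a standard Seiberg--Witten argument, for which we use
the conventions of \cite[\S1]{leb}. By Taubes \cite{tau}, the canonical
spin$^c$ structure has odd invariant for any metric and any perturbation whose
harmonic part $\psi$ satisfies $([\psi]-2\pi c_1^+)\cdot[\omega]>0$. Take the
metric given by (a), and let $\psi$ be the harmonic representative of
$\eta[\omega]$. If $c_1\cdot[\omega]\leq0$, the inequality holds for all
$\eta>0$. But for small $\eta$, the Weitzenb\"ock formula excludes irreducible
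solutions.

Now assume (c). By Liu \cite{liu} and Ohta--Ono \cite{oo}, $M$ is diffeomorphic
to a rational surface or to a blow-up of a ruled surface. On such a manifold,
the symplectic form is unique up to deformation and diffeomorphism
\cite{ll1,ll2}, exceptional spheres persist under deformation \cite{mcd1}, and
cohomologous deformation-equivalent forms are isotopic \cite{mcd2}.

So let $X$ be any K\"ahler surface diffeomorphic to $M$. We may identify $M$
with $X$ in such a way that $\omega$ is a deformation of a K\"ahler form. Then
$\alpha=[\omega]$ lies in the component of $\{\alpha^2>0\}$ containing the
K\"ahler cone, is positive on every $(-1)$-curve, and satisfies
$K_X\cdot\alpha<0$. It suffices to choose $X$ so that each such class contains a
K\"ahler metric of positive scalar curvature; its K\"ahler form will then be
isotopic to $\omega$. We will use the Nakai--Moishezon criterion for real
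classes \cite{cp}. Notice that $\alpha$ is automatically positive on curves of
non-negative square.

If $M$ is rational, take $X$ to be $\CP_1\times\CP_1$, or $\CP_2$ blown up at
a finite, possibly empty, set of very general points of a smooth cubic. In the
latter case, the proper transform of the cubic represents $-K_X$, and
$\mathrm{Pic}(X)$ injects into its Picard group. So no curve is disjoint from
it, and by adjunction every other negative curve is a $(-1)$-curve. Hence
$\alpha$ is K\"ahler, and Theorem \ref{cases}(i) applies.

If $M$ is irrational, we choose $X$ as in Theorem \ref{cases}(iii), with no
negative section. When $M$ is minimal, projectivize a semistable bundle whose
degree has the appropriate parity. Otherwise, start from
$\mathbb P(\cO\oplus L)$, where $L$ is a non-trivial line bundle of degree $0$.
This has no negative section, and just two sections of square $0$. Since
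$q\geq1$, the normal bundle of a section of square $j>0$ has $h^0\leq j$. The
sections of square $j$ thus depend on at most $j$ parameters, and none passes
through more than $j$ points of a very general finite set. Blowing up such a set
creates no negative section.

It remains to see that $\alpha$ is K\"ahler, as Theorem \ref{cases}(iii) will
then apply. Adding a large multiple of $F$ to an ample class gives a K\"ahler
class which is positive on $c_1$. If $\alpha$ is not K\"ahler, let $\beta$ be
the first non-K\"ahler class on the segment from this class to $\alpha$. Then
$\beta$ is nef, $\beta^2>0$, $K_X\cdot\beta<0$, and $\beta\cdot B=0$ for some
irreducible curve $B$, necessarily negative. This curve is neither a section
nor a $(-1)$-curve, so $B\cdot F\geq2$. Lemma \ref{log}(i), applied to a log
resolution of $B$, shows that $K_X+B$ is pseudo-effective. This contradicts
$(K_X+B)\cdot\beta<0$.
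\end{proof}

Theorem \ref{main} involves only finitely many trees, but the profiles on each
of them still form an infinite-dimensional family. In the cases computed above,
piecewise linear profiles with very few corners were enough. We have not proved
that this is always so, but it suggests the following:

\begin{conj}
Inside the set of K\"ahler classes with $c_1\cdot\alpha>0$ on a compact complex
surface, those which contain a K\"ahler metric of positive scalar curvature form
a locally semi-algebraic subset.
\end{conj}

Theorem \ref{cases} confirms this for the surfaces in (i) and (iii).

\end{document}
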